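# Deterministic Bipartite Matching in $\tilde O(m+n^{1.5})$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that finds a maximum matching in a bipartite graph with $n$ vertices and $m$ edges in $\tilde O(m+n^{1.5})$ time. This improves the $\tilde O(m^{1/3}n^{5/3})$ bound of Chuzhoy and Khanna and the later $\tilde O(n^2)$ bound of Bernstein, Blikstad, Li, Saranurak and Tu. The running time is near-linear for all $m\ge n^{1.5}$. Previously this was achieved only by randomized interior-point methods. Our algorithm uses multiplicative weight updates, local search and augmenting paths, and its analysis is self-contained.

## 1. Introduction

Let $G=(L,R,E)$ be a simple bipartite graph with vertex set $V=L\cup R$. It has $n$ vertices, $m\ge1$ edges and maximum matching size $\nu$. The notation $\tilde O$ hides factors polylogarithmic in $n$. We use a word RAM with $O(\log n)$-bit words.

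### Previous results

| Source | Time | Deterministic | Method |
|---|---|---|---|
| Hopcroft–Karp [1] | $O(m\sqrt n)$ | yes | combinatorial |
| Chuzhoy–Khanna [2] | $\tilde O(m^{1/3}n^{5/3})$ | yes | combinatorial |
| Chuzhoy–Khanna [3]; Bernstein et al. [4] | $n^{2+o(1)}$ | no | combinatorial |
| Bernstein et al. [5] | $\tilde O(n^2)$ | yes | combinatorial |
| van den Brand et al. [6] | $\tilde O(m+n^{1.5})$ | no | interior point |
| Chen et al. [7]; van den Brand et al. [8, 9] | $m^{1+o(1)}$ | yes, in [8, 9] | interior point |

Li [10] finds a unit-capacity maximum flow of value $F$ by augmenting paths in randomized time $(m+nF)n^{o(1)}$. Li and Wice [11] obtain time $m^{1+o(1)}$ without an interior-point method. Both papers use the dynamic min-ratio cut structure of [9], whose overhead is larger than any polylogarithm. To our knowledge, the best previous deterministic bound is $\min\{m^{1+o(1)},\tilde O(n^2)\}$, which is near-linear only when $m=\tilde\Omega(n^2)$.

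### New results

**Theorem 1.** A maximum matching of $G$ can be computed deterministically in time $\tilde O(m+n\sqrt\nu)$, and hence in time $\tilde O(m+n^{1.5})$.

For any fixed $c>0$, this compares with earlier work as follows.

- For $n^{1+c}\le m\le n^{2-c}$, it is polynomially faster than all of [1–5]. At $m=n^{1.5}$ the time drops from $n^2$ to $n^{1.5}$, up to logarithmic factors.
- For $n^{1.5}\le m\le n^{2-c}$, it is faster than every previous deterministic algorithm, combinatorial or not. It replaces the $m^{o(1)}$ overhead of [8, 9] by a polylogarithmic one.
- It matches the randomized bound of [6]. For $m\le n^{1.5-c}$, the $m^{1+o(1)}$ algorithms remain faster.

The algorithm is combinatorial in the sense of [2]: it uses multiplicative weights, but no interior-point method, linear-system solver or matrix multiplication. The exponent of the logarithm is large, and we have not optimized it. By the standard reduction used in [2], maximum $s$–$t$ flow in directed graphs with uniform vertex capacities can also be computed deterministically in $\tilde O(m+n^{1.5})$ time.

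Theorem 1 follows from two further results.

**Theorem 2.** Given a matching $M$, a maximum matching can be computed deterministically in time $\tilde O(m+n(1+\nu-|M|))$.

**Theorem 3.** For $0<\varepsilon\le1$, a matching of size at least $(1-\varepsilon)\nu$ can be computed deterministically in time $\tilde O(m+n/\varepsilon)$.

*Proof of Theorem 1.* A greedy maximal matching has size $\nu_0\in[\nu/2,\nu]$. Apply Theorem 3 with $\varepsilon=1/\sqrt{\nu_0}$, and then apply Theorem 2. ∎

### Approach and credit

Both theorems use one data structure, which we call the *guard*. An algorithm raises vertex heights while respecting constraints on a changing set of only $\tilde O(n)$ edges. The guard chooses these edges so that all $m$ constraints stay nearly satisfied.

Searching for augmenting paths in a sparse subgraph is an idea of Karger and Levine [12]. Li [10] extended it to directed graphs, and our potential in Section 6 is modelled on his logarithmic energy. The witness graph in Section 5 is inspired by the cut-matching game of Khandekar, Khot, Orecchia and Vishnoi [13]. We need no cut player, because we repair the witness only along cuts that the heights themselves reveal. This is how we avoid both randomization and $n^{o(1)}$ overhead.

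Rule 1 in Section 5 is local load balancing in the spirit of Awerbuch and Leighton [14]. Iterative matching methods with $\tilde O(1/\varepsilon)$ rounds are known, for example [15]. Ours must also tolerate an edge set that changes adversarially, and it uses the discrete-gradient device from numerical integration. We also use ball growing, the logarithmic method [16], and Euler-tour rounding [17].

**Conventions.** We assume that $n$ exceeds a suitable constant, and set
$$\ell=\lceil 200\ln n\rceil,\qquad C=2\ell^{78}.$$
Constants in $O(\cdot)$ are absolute, so one extra factor of $\ell$ dominates them. An edge is written $uv$ with $u\in L$ and $v\in R$, and is directed from $u$ to $v$.

## 2. The guard

The guard maintains integer heights $y_v$, initially $0$, a vertex set $S$, initially empty, and an edge set $H\subseteq E$. The *slack* of $e=uv$ is $s_e=y_v-y_u$. A *tick* adds $1$ to the height of every vertex in $S$. The user has three operations.

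- **Reset** empties $S$.
- **Add**$(v)$ inserts a vertex $v\notin S$ into $S$.
- **Advance**$(t)$ performs $t$ ticks, unless the guard *interrupts* it earlier. It reports the number of ticks performed.

The guard changes $H$ only at initialization and at the end of an Advance, and it reports all changes. The user may act adaptively, but must use at most $2^\ell$ ticks and keep the following promise.

> **(P)** Over any run of consecutive ticks during each of which $e\in H$, the slack $s_e$ decreases by at most $\ell$.

**Theorem 4.** There is a deterministic guard with the following properties.

1. After every operation, $s_e\ge -C$ for **every** $e\in E$, and $|H|=\tilde O(n)$.
2. The total number of interruptions and changes to $H$ is $\tilde O(m)$.
3. The total time is $\tilde O(m+n)$, plus $\tilde O(n)$ per Reset and $\tilde O(1)$ per Advance.

Sections 3 and 4 apply Theorem 4. Sections 5 and 6 prove it.

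## 3. Augmenting paths: proof of Theorem 2

Start a guard, and let $t$ be the total number of ticks so far. A *search* calls Reset, adds all free vertices of $L$ to $S$, and closes $S$ under two rules:

- If $uv\in H$, $u\in S$ and $v\notin S$, add $v$ with parent $u$.
- If $v\in S\cap R$ is matched, add its partner with parent $v$.

If a free vertex of $R$ is added, the parent pointers give an augmenting path in $G$. It does not matter whether its edges are still in $H$. We augment $M$ and start a new search.

If instead $S$ becomes closed, we call Advance$(Cn-t)$. After an interruption we resume the same search with the updated $H$. The algorithm stops when $t=Cn$.

No edge of $H$ leaves $S$ during a tick, so (P) holds. During each tick, $|S\cap L|-|S\cap R|$ equals the number of free vertices of $L$. The matching only grows, so for the final $M$,
$$\sum_{u\in L}y_u-\sum_{v\in R}y_v\ \ge\ t(|L|-|M|).$$
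Now fix a maximum matching. Each of its edges satisfies $y_u-y_v\le C$, and all heights lie in $[0,t]$. The left side is therefore at most $C\nu+t(|L|-\nu)$. Hence $\nu-|M|\le C\nu/t<1$, and $M$ is maximum.

A search scans the $H$-edges of a vertex once, when the vertex joins $S$. It also examines each edge inserted into $H$. So a search costs $\tilde O(n)$, plus $\tilde O(1)$ per change or interruption. The number of searches is one more than the number of augmentations, and Theorem 4 gives the time bound. ∎

## 4. Approximate matching: proof of Theorem 3

Let $T=\lceil C/\varepsilon\rceil$. If $T>n$, apply Theorem 2 to the empty matching. So assume $T\le n$.

We maintain weights $x_e\ge0$, initially $0$, and write $x(a)=\sum_{e\ni a}x_e$. Each vertex $a$ has a price $p_a$, initially $0$, and a queue $q_a$, initially $1$. In each step the queue gains $1$ and loses $x(a)$. We show that the queues stay small enough for the average of $x$ to be a nearly optimal fractional matching.

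Let $K(q)=(q^2+1)/2$ for $|q|\le1$, and $K(q)=|q|$ otherwise. For $\lambda\ge0$, define
$$g(q,\lambda)=\int_0^1K'\big(q+t(1-\lambda)\big)\,dt .$$
Then $K(q)\ge|q|$, $|g|\le1$, and
$$K(q+1-\lambda)-K(q)=(1-\lambda)\,g(q,\lambda).\tag{1}$$

Put $\xi=n^{-5}$. Start a guard and perform the following step $T$ times.

1. Let $J$ be the current set $H$. Set $x_e\gets\max(x_e,\xi)$ on $J$, and $x_e\gets0$ off $J$.
2. Find $d\in[-1,1]^V$ and weights $x'$ supported on $J$ such that, for all $uv\in J$ and $a\in V$,
$$0\le x'_{uv}-\frac{x_{uv}}{1-(d_u+d_v)/20}\le\xi,\qquad |d_a-g(q_a,x'(a))|\le\xi.\tag{2}$$
3. Set $x\gets x'$, $\ q_a\gets q_a+1-x'(a)$ and $p_a\gets p_a+d_a$.
4. If this is step $t$, bring the heights to $y_u=t+\lfloor p_u\rfloor$ on $L$ and $y_v=t-\lfloor p_v\rfloor$ on $R$.

In item 4 each height grows by $0$, $1$ or $2$. So we Reset, add the vertices that need $2$, tick once, add those that need $1$, and tick again. Between steps,
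$$0\le s_{uv}+p_u+p_v<2.\tag{3}$$

**Solving (2).** Differentiating the integral gives $|\partial g/\partial\lambda|\le\min(1/2,\,2/|1-\lambda|)$ almost everywhere. Thus $\lambda\,|\partial g/\partial\lambda|\le5/2$, so $g$ is $\frac52$-Lipschitz in $\ln\lambda$.

Let $\lambda_a(d)$ be the sum of $x_{uv}/(1-(d_u+d_v)/20)$ over the edges at $a$. Either $\lambda_a\equiv0$, or $\ln\lambda_a$ is $\frac19$-Lipschitz on $[-1,1]^V$ in the maximum norm. Hence
$$d\mapsto\big(g(q_a,\lambda_a(d))\big)_{a\in V}$$
is a $\frac5{18}$-contraction of the cube.

Iterate this map $O(\log n)$ times, then round the resulting weights up. Since $g$ is $\frac12$-Lipschitz in $\lambda$, precision $O(\log n)$ bits suffices for (2). The value of $g$ is computed from (1), or as $K'(q)$ when $\lambda=1$. The next lemma bounds all magnitudes by $\operatorname{poly}(n)$. So item 2 takes $\tilde O(n+|J|)$ time.

**Lemma 5.** After $t\le T$ steps, whatever the sets $J$ were,
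$$\sum_aK(q_a)+20\sum_ex_e\ \le\ n+\sum_ap_a+t/n.$$
In particular, $\sum_e x_e\le n^2/10$.

*Proof.* The second claim follows from the first because $p_a\le t\le n$. The first holds for $t=0$. In the next step, item 1 increases the left side by at most $20m\xi$. By (1) and (2), item 3 increases $\sum_aK(q_a)$ by at most
$$\sum_ad_a-\sum_{uv}x'_{uv}(d_u+d_v)+\xi\Big(n+2\sum_ex'_e\Big).$$
Also by (2),
$$20(x'_{uv}-x_{uv})\le x'_{uv}(d_u+d_v)+22\xi .$$
The terms $x'_{uv}(d_u+d_v)$ cancel. The induction hypothesis and (2) give $\sum_ex'_e\le n^2$. So the total increase is at most $\sum_ad_a+O(n^2\xi)\le\sum_a d_a+1/n$. ∎

**The promise holds.** If $uv\in J$, then (2) gives $\ln(x'_{uv}/x_{uv})\ge(d_u+d_v)/20$. Over consecutive steps with $uv\in J$, the weight starts at least $\xi$ and ends at most $n^2$, and item 1 never lowers it. So $p_u+p_v$ grows by at most $140\ln n$ over these steps.

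A run of ticks consists of whole steps and at most two other ticks. By (3), the slack falls by at most $140\ln n+4\le\ell$. Thus (P) holds, and the $T$ steps take $\tilde O(m+nT)$ time.

**The average is nearly optimal.** Theorem 4 and (3) give $p_u+p_v\le C+2$ on every edge. Summing over a maximum matching, and using $p_a\le T$ for the other vertices,
$$\sum_ap_a\le\nu(C+2)+(n-2\nu)T.$$
Let $\bar x$ be the sum of the $T$ vectors $x'$, divided by $T+1$. At the end, $q_a=(T+1)(1-\bar x(a))$. Lemma 5 gives
$$\sum_a|1-\bar x(a)|\le n-2\nu+\frac{\nu(C+4)+1}{T+1}.$$
Divide each $\bar x_{uv}$ by $\max(1,\bar x(u),\bar x(v))$. The result is a fractional matching of value at least
$$\sum_e\bar x_e-\sum_a\max(\bar x(a)-1,0)=\frac12\sum_a\big(1-|1-\bar x(a)|\big)\ \ge\ \nu-\frac{\nu(C+5)}{2T}.$$
Round its entries down to multiples of $2^{-b}$, where $b=\lceil\log_2(2mn)\rceil$. This loses at most $1/(2n)$, so the value is still at least $\nu(1-C/T)\ge(1-\varepsilon)\nu$.

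**Rounding to a matching.** For $i=b,\dots,1$, consider the edges whose value is an odd multiple of $2^{-i}$. Partition them into closed trails and open trails, so that each odd-degree vertex ends exactly one open trail and no other vertex ends one. Along each trail, alternately add and subtract $2^{-i}$, starting with an addition.

Closed trails have even length, so only the ends of open trails change their load. Such a vertex had load at most $1-2^{-i}$, because its load was an odd multiple of $2^{-i}$. So feasibility is preserved, the value does not decrease, and all entries become multiples of $2^{-(i-1)}$. After $O(mb)$ time we have an integral matching. ∎

## 5. Guarding one batch of edges

The guard divides the edges into *batches* of similar slack. A batch tracks the heights approximately and scans edges only to update this approximation. The key fact is Lemma 10: the scanning is accompanied by a proportional net *increase* of slack.

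The parameters are
$$\phi=\ell^{-3},\quad\beta=\ell^{-12},\quad\delta=\ell^{-16},\quad\tau=\ell^{-21},\quad\omega=\ell^{18},\quad A=\ell^4,\quad B=8\ell^7 .$$
The *spread* of a function on a set is its maximum minus its minimum.

**Lemma 6 (thin cuts).** Let $|X|<2^\ell$, let $h>0$, and let $1/\zeta\ge2$ be an integer. Suppose $f:X\to\mathbb R$ has spread at least $5h\ell/\zeta$. Then there is a threshold $c$ such that, for $U=\{f\ge c\}$ and $\mu=\min(|U|,|X\setminus U|)$:

- $\mu\ge1$;
- the *band* $\{c-h\le f<c+h\}$ has at most $\zeta\mu$ elements.

Given the extreme values of $f$, the threshold can be found with $O(\ell/\zeta)$ counting queries.

*Proof.* Let $c_0$ be the midpoint of the range of $f$. First suppose $|\{f\ge c_0\}|\le|X|/2$. For $0\le i\le\ell/\zeta$, let $n_i=|\{f\ge c_0+2ih\}|\ge1$. Since $(1+\zeta)^{\ell/\zeta}\ge2^\ell$, some $i<\ell/\zeta$ has $n_i\le(1+\zeta)n_{i+1}$. Take $c=c_0+(2i+1)h$. In the other case, argue in the same way with $n_i=|\{f<c_0-2ih\}|$ and $c=c_0-(2i+1)h$. ∎

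### 5.1 State

A batch is created from at most $N$ edges and an integer *step* $\theta\ge\ell$. We call $N$ its *capacity* and put $D=\lceil N/n\rceil$.

A vertex with $k$ edges in the batch is replaced by $\lceil k/D\rceil$ *nodes*, each taking at most $D$ of these edges. A node has the side and the height of its vertex. The number of nodes satisfies $n'\le\min(2N,\,n+2N/D)$. Considering the cases $N\le n$ and $N>n$ gives
$$n'\le3n,\qquad n'D\le4N.\tag{4}$$

The batch maintains the following.

- **Live edges $F$.** Initially all its edges are live. An edge stops being live when the batch *ejects* it or when Section 6 *withdraws* it. Withdrawals may occur between any two rule applications.
- **Marks.** These are a multiset $Q$ of *tokens*, each of weight $\tau$, and a set $W$ of *witness edges*, each of weight $\beta$. Both start empty. Marks are placed on live edges, and they stay if the edge is withdrawn. Every marked edge belongs to $H$.
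- **Clusters.** These partition the nodes, and initially there is one cluster. Every live or marked edge lies inside a cluster.
- **Recorded heights $\hat y_a$.** They equal $y_a$ at creation. The *lag* of node $a$ is $z_a=y_a-\hat y_a$.

An edge $e=ab$ inside a cluster has *recorded slack*
$$\hat s_e=\hat y_b-\hat y_a=s_e+z_a-z_b.$$

The marks are meant to reproduce the live degrees. The error at node $a$ is
$$r(a)=\deg_F(a)/D-\beta\deg_W(a)-\tau\deg_Q(a).$$
Put $f(a)=r(a)$ on left nodes and $f(a)=-r(a)$ on right nodes.

For a node set $U$, let $F^+(U)$ and $F^-(U)$ count the live edges leaving and entering $U$. Define $W^\pm(U)$ and $Q^\pm(U)$ likewise. We omit $U$ when it is clear. Summing the definition of $f$ over $U$ gives
$$\frac{F^--F^+}{D}=\beta(W^--W^+)+\tau(Q^--Q^+)-\sum_{a\in U}f(a).\tag{5}$$
In particular, $f$ sums to zero on every cluster.

To *split* a cluster $X$ along $U$, replace it by $U$ and $X\setminus U$. Eject all live edges between the two parts, and remove all marks between them. The *size* of the split is $\min(|U|,|X\setminus U|)$.

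### 5.2 Rules

The batch repeatedly applies the first applicable rule below. No tick occurs while a rule is applicable.

**Rule 1.** Let $k(a)=\lfloor r(a)/\tau\rfloor$. Add a token to a live edge $ab$ with $k(a)+k(b)\ge2$, or remove a token from an edge $ab$ with $k(a)+k(b)\le-2$.

**Rule 2.** If $f$ has spread at least $\delta$ on a cluster, apply Lemma 6 to $f$ with $h=3\tau$ and $\zeta=\phi$. Split the cluster along $U$.

**Rule 3.** If $z$ has spread at least $\omega\theta$ on a cluster $X$, apply Lemma 6 to $z$ with $h=3\theta$ and $\zeta=\delta$. Let $Z$ be the smaller of $U$ and $X\setminus U$, so that $|Z|=\mu$.

- If $W^+(U)+W^-(U)\ge\phi\mu/8$, perform a **shift**: increase $\hat y$ by $\theta$ on $U$. Only differences within a cluster matter, so when $Z\ne U$ we implement this by decreasing $\hat y$ on $Z$.
- Otherwise perform a **repair**, described below.

Lemma 6 applies in both rules, because $15\tau\ell/\phi\le\delta$ and $15\ell/\delta\le\omega$.

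Repairs use some bookkeeping to keep the witness degrees small. Each witness edge has a *rank* $i\ge0$. One of its ends is its *owner* and the other is its *receiver*.

A node becomes *$i$-hot* when it is the receiver of $2B$ current witness edges of rank $i$. It stays $i$-hot until this number drops to $B$, at which point it *cools*. Let $\chi_i(a)$ count the edges of the batch, live or not, that join $a$ to $i$-hot nodes. Whenever $\chi_i(a)<\phi D/2$, we immediately remove all rank-$(i+1)$ witness edges owned by $a$. We call this an *eviction*.

A **repair** has three stages.

1. Remove all witness edges between $Z$ and $X\setminus Z$.
2. Process each $a\in Z$ once. Call an edge at $a$ *available* if it is live and leads to a node of $X\setminus Z$ not yet chosen as a receiver in this repair. Skip $a$ if it owns $A$ witness edges or has fewer than $\phi D$ available edges. Otherwise take the least $i$ such that some available edge leads to a node that is not $i$-hot. Add one such edge to $W$, with owner $a$ and rank $i$.
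3. If fewer than $\phi\mu$ edges were added, the repair *fails*, and we split $X$ along $U$.

The edges added in a repair form a matching. When $a$ acquires an edge of rank $i+1$, all its available edges lead to $i$-hot nodes. So at that moment
$$\chi_i(a)\ge\phi D.\tag{6}$$

### 5.3 Analysis

All bounds below hold after any finite number of rule applications.

**Lemma 7.**

(a) Every node set $Y$ spans at most $\ell|Y|$ witness edges.

(b) Every node has $\deg_W(a)\le\ell^9$.

(c) Every node has $\tau\deg_Q(a)\le2$.

Consequently, the marks at a node weigh at most $3$, and $-3\le r(a)\le1$.

*Proof.* (a) We claim that every $Y$ with $|Y|\ge2$ has a partition into two nonempty parts whose crossing witness edges form a matching. This holds initially, and removals preserve it. After stage 2 of a repair, the witness edges with exactly one end in $Z$ form a matching. This proves the claim if $Z$ divides $Y$. Otherwise $Y$ gained no edge.

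For $1\le p\le q$ we have $p\log_2p+q\log_2q+p\le(p+q)\log_2(p+q)$. By induction, a nonempty $Y$ spans at most $|Y|\log_2|Y|\le\ell|Y|$ witness edges.

(b) Consider a moment when no eviction is pending. Let $w_i$ be the number of witness edges of rank $i$. At most $w_i/B$ nodes are $i$-hot, so $\sum_a\chi_i(a)\le Dw_i/B$. Every owner of a rank-$(i+1)$ edge has $\chi_i(a)\ge\phi D/2$ and owns at most $A$ edges. Thus
$$w_{i+1}\le\frac{2A}{\phi B}\,w_i=\frac{w_i}4 .$$
Since $w_0\le n'\ell<4^\ell$, all ranks are below $\ell$. A node is the receiver of at most $2B$ edges of each rank. Its degree is therefore at most $A+2B\ell\le\ell^9$. Edges are added only when no eviction is pending, so the bound always holds.

(c) We always have $r\le1$. When a token is added at $a$, the other end has $k\le1/\tau$, so $r(a)\ge2\tau-1$. Hence $\tau\deg_Q(a)\le1-r(a)\le2-2\tau$ just before the addition. ∎

**Lemma 8.** The sizes of all splits sum to at most $n'\ell$. The batch ejects at most $20N/\ell^2$ edges.

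*Proof.* A node is on the smaller side of a split at most $\log_2n'\le\ell$ times. This gives the first claim. By (4), it remains to show that a split of size $\mu$ ejects at most $5\phi\mu D$ edges.

*Splits by Rule 2.* Rule 1 does not apply. So $f(a)-f(b)<3\tau$ on live edges $ab$, and $f(b)-f(a)\le\tau$ on edges $ab$ carrying a token. Hence every live edge leaving $U$, and every token entering $U$, has an end in the band. This gives
$$F^+\le\phi\mu D,\qquad \tau Q^-\le2\phi\mu .$$
Lemma 7(b) gives $\beta W^-\le\beta\ell^9\mu=\phi\mu$. Also $\sum_Uf\ge0$, because $U$ is an upper level set of a function with sum zero. Now (5) gives $F^-\le4\phi\mu D$, so $F^++F^-\le5\phi\mu D$.

*Splits by failed repairs.* Every crossing live edge is in one of three groups.

- It meets the new matching. There are fewer than $2\phi\mu D$ such edges.
- It meets a node of $Z$ skipped for owning $A$ edges. After stage 1, all edges owned by nodes of $Z$ lie inside $Z$. By Lemma 7(a), there are at most $\ell\mu/A=\phi\mu$ such nodes. They have at most $\phi\mu D$ edges.
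- It was available at a node of $Z$ that had fewer than $\phi D$ available edges. There are at most $\phi\mu D$ such edges. ∎

**Lemma 9.** In total, $O(\ell^{10}n')$ witness edges are added, and Rule 1 is applied $O(\ell n'/\tau^2)$ times. Hence all marks ever created have total weight $O(\ell^{22}n')$.

*Proof.* Let $I$ be the number of witness edges added. There are at most $I/B$ coolings. Each lowers the counters $\chi_i(a)$ by at most $D$ in total.

Consider an eviction of rank-$(i+1)$ edges at $a$. By (6), $\chi_i(a)$ has fallen by at least $\phi D/2$ since $a$ last acquired such an edge. For fixed $a$ and $i$, these time intervals are disjoint. So the number of evicted edges is at most
$$A\cdot\frac{DI/B}{\phi D/2}=\frac I4 .$$

Stage 1 of the successful repairs removes at most $I/8$ edges in total. A split of size $\mu$, together with the failed repair causing it, if any, removes at most $(\ell^9+1)\mu$ edges. At most $n'\ell$ edges remain. Therefore
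$$I\le I/4+I/8+(\ell^9+2)n'\ell,$$
and $I=O(\ell^{10}n')$.

For Rule 1, use the potential $\sum_ak(a)^2$. It starts at most $n'/\tau^2$, and each application of Rule 1 lowers it by at least $2$. Any other unit change of some $k(a)$ raises it by $O(1/\tau)$, since $|k(a)|\le3/\tau$. The other unit changes number

- at most $n'/\tau$ from decreases of live degrees;
- $O(I\beta/\tau)=O(n'/\tau)$ from changes to $W$;
- $O(n'\ell/\tau)$ from tokens removed in splits, by Lemmas 7(c) and 8.

So Rule 1 is applied $O(\ell n'/\tau^2)$ times. The total weight created is $O(\ell n'/\tau)+\beta I=O(\ell^{22}n')$. ∎

Define the *volume* of the batch as $\mathrm{Vol}=D\sum_{\text{shifts}}\mu$. It is at least $\sum_{\text{shifts}}(F^++F^-)$. A shift increases $\hat s$ by $\theta$ on edges entering $U$, and decreases it by $\theta$ on edges leaving $U$.

**Lemma 10.** The spread of $z$ on a cluster never exceeds $\omega\theta$. Under (P),
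$$\sum_{\text{shifts}}\big(F^-(U)-F^+(U)\big)\ \ge\ \delta\,\mathrm{Vol}-\ell^{41}N .$$

*Proof.* Before a tick, the spread is an integer below $\omega\theta$, and a tick changes it by at most $1$. In a shift the band has fewer than $\mu$ nodes, so some node lies below the band. Lowering $z$ by $\theta$ on $U$ therefore leaves the minimum unchanged and does not raise the maximum. Splits cannot increase the spread. This proves the first claim.

Consider a shift. Rule 2 does not apply and $f$ sums to zero on $X$, so $|f|\le\delta$ on $X$. Hence $|\sum_Uf|=|\sum_Zf|\le\delta\mu$.

Call a mark leaving $U$ *far* if its left end is outside the band. Let $\kappa$ be the total weight of the far marks. The other marks leaving $U$ weigh at most $3\delta\mu$. By (5) and $\beta\phi=\ell\delta$,
$$
\begin{aligned}
\frac{F^--F^+}{D}&\ge\beta(W^++W^-)-2(\beta W^++\tau Q^+)-\delta\mu\\
&\ge(\ell/8-7)\,\delta\mu-2\kappa\ \ge\ \delta\mu-2\kappa.
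\end{aligned}\tag{7}
$$

We claim that each mark is far in at most $\omega$ shifts. Suppose it lies on $e=ab$. Let $s^*$ be the largest value of $s_e$ since the mark was created, and put $\pi=\hat s_e-s^*$. The edge is in $H$ throughout the life of the mark. So (P) gives $0\le s^*-s_e\le\ell\le\theta$, that is,
$$z_a-z_b-\theta\ \le\ \pi\ \le\ z_a-z_b .$$
Initially $\pi\le\omega\theta$. It changes as follows.

- A tick does not increase $\pi$.
- If $e$ enters $U$ in a shift, then $z_a<z_b$. So $\pi<0$ before the shift and $\pi<\theta$ after it.
- If $e$ leaves $U$ in a shift, then $\pi$ falls by $\theta$. If the mark is far, then $z_a-z_b>3\theta$, so $\pi>2\theta$ beforehand.

Thus $\max(\pi,\theta)$ never increases, and it falls by $\theta$ whenever the mark is far. This proves the claim.

By Lemma 9, $\sum_{\text{shifts}}\kappa=O(\omega\ell^{22}n')=O(\ell^{40}n')$. Now sum (7), multiply by $D$, and use (4). ∎

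**Lemma 11.** Apart from updating lags under ticks, a batch takes $\tilde O(N+\mathrm{Vol})$ time. This includes scanning the edges at $Z$ in every shift.

*Proof.* Store the nodes of each cluster in balanced search trees with subtree counts, ordered by $f$ and by $z$. Spreads and thin cuts then take $\tilde O(1)$ time. Keep lists of the edges and clusters to which a rule applies.

Whenever $k(a)$ changes, re-examine the at most $D$ edges at $a$. By the proof of Lemma 9, this happens $\tilde O(n')$ times. Nodes become hot or cool $\tilde O(n')$ times, each at cost $\tilde O(D)$. Each withdrawal needs $\tilde O(1)$ further time.

A shift, repair or split costs $\tilde O(\mu D)$ if we work from the smaller side. The values $\mu$ sum to $\tilde O(n')$ over splits and failed repairs, by Lemma 8. They also sum to $\tilde O(n')$ over successful repairs, by Lemma 9, because each such repair adds at least $\phi\mu$ edges. Now use (4). ∎

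## 6. Proof of Theorem 4

### 6.1 Construction

Put
$$\gamma=\ell^{-17},\qquad\Gamma=\ell^{59},\qquad\Lambda=\ell^{77},\qquad\rho(s)=\Lambda+\max(s,0).$$
For $j<0$, let $\theta_j=\ell$ and $\sigma_j=j\Gamma\ell$. Let $\sigma_0=0$, and for $j\ge0$ let
$$\theta_j=\ell\lfloor\rho(\sigma_j)/\Lambda\rfloor,\qquad\sigma_{j+1}=\sigma_j+\Gamma\theta_j .$$
Then for every integer $j$,
$$\tfrac12\gamma\rho(\sigma_j)\ \le\ \sigma_{j+1}-\sigma_j=\Gamma\theta_j\ \le\ \gamma\rho(\sigma_j).\tag{8}$$

*Class $j$* holds at most one batch at each level $i=0,\dots,\lceil\log_2m\rceil$. This batch has capacity $2^i$ and step $\theta_j$. The set $H$ consists of the edges that are marked in some existing batch.

Each edge is either live in exactly one batch or *waiting*. Initially all edges are waiting. From now on, $\hat s_e$ is the recorded slack of $e$ in the batch where it is live. For a waiting edge we put $\hat s_e=s_e$.

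To *file* a waiting edge $e$:

1. Choose the class $j$ with $\sigma_j\le s_e<\sigma_{j+1}$.
2. Find the least $i$ such that $e$ and the live edges of this class at levels at most $i$ number at most $2^i$.
3. Discard the batches of this class at levels at most $i$. Create a level-$i$ batch from their live edges and $e$.

A live edge of class $j$ *expires* as soon as $|\hat s_e-\sigma_j|>2\Gamma\theta_j$, and it is withdrawn at once. This needs to be checked only at batch creation and at shifts. Expired and ejected edges become waiting.

At initialization and after each tick, the guard files edges and applies rules until no edge is waiting and no rule applies. The bounds below hold after every finite number of these actions, so they also prove termination.

The value $\hat s_e$ changes in only two ways.

- A shift changes it by $\pm\theta_j$.
- When $e$ leaves its batch by ejection, expiry or discarding, $\hat s_e$ *jumps* to $s_e$. By Lemma 10, a jump has size at most $\omega\theta_j$.

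Since $\omega+1\le\Gamma$, an edge of class $j$ satisfies
$$|s_e-\sigma_j|,\ |\hat s_e-\sigma_j|\ \le\ 3\Gamma\theta_j\ \le\ 3\gamma\rho(\sigma_j),\tag{9}$$
up to and including the moment when it leaves the class.

### 6.2 The potential

Define
$$\psi(s)=\begin{cases}\ln(1+s/\Lambda),&s\ge0,\\ 1-e^{-s/\Lambda},&s\le0,\end{cases}\qquad\Psi=\sum_{e\in E}\psi(\hat s_e).$$
Initially $\Psi=0$. We have $(\ln\psi')'=-1/\rho$ and $\rho\psi'\ge1$. Hence, on the interval in (9), both $\rho$ and $\psi'$ are within a factor $1\pm O(\gamma)$ of their values at $\sigma_j$.

Give class $j$ the weight $c_j=\theta_j\psi'(\sigma_j)$. By (8),
$$c_j\ge\tfrac12\ell^{-76},\qquad c_0=\ell^{-76}.\tag{10}$$
Suppose an edge leaves class $j$ and is next filed in class $j'$. No tick occurs in between, so its slack satisfies (9) for both classes. Then (8) gives $c_{j'}\le(2+O(\gamma))c_j\le3c_j$.

Let $I_j$ be the number of filings into class $j$ so far. Let $N_j$ and $\mathrm{Vol}_j$ be the total capacity and total volume of all batches created in class $j$ so far. Put
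$$\mathbf I=\sum_jc_jI_j,\qquad\mathbf N=\sum_jc_jN_j,\qquad\mathbf V=\sum_jc_j\mathrm{Vol}_j .$$

**Bounding capacity.** When a level-$i$ batch is created, the minimality of $i$ implies that more than $2^{i-1}$ of its edges are new or come from lower levels. Charge $2$ to each of these edges. Between filings the level of an edge never decreases, and there are at most $\ell$ levels. So $N_j\le2\ell I_j$, and $\mathbf N\le2\ell\,\mathbf I$.

By Lemma 8, class $j$ ejects at most $20N_j/\ell^2$ edges. There are at most $N_j$ jumps in class $j$, so its recorded slacks move by at most $\theta_j(\mathrm{Vol}_j+\omega N_j)$ in total. An edge must move by more than $\Gamma\theta_j$ between filing and expiry. So at most $(\mathrm{Vol}_j+\omega N_j)/\Gamma$ edges expire. The first filing of every edge is into class $0$. Hence
$$\mathbf I\le mc_0+3\Big(\frac{20\,\mathbf N}{\ell^2}+\frac{\mathbf V+\omega\mathbf N}{\Gamma}\Big).$$
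Substitute this into $\mathbf N\le2\ell\,\mathbf I$. The coefficient of $\mathbf N$ on the right is $O(1/\ell)\le1/2$, so
$$\mathbf N\le4\ell^{-75}m+12\ell^{-58}\mathbf V.\tag{11}$$

**Bounding volume.** A shift in class $j$ changes $\Psi$ by at least
$$c_j\big(F^--F^+-O(\gamma)(F^-+F^+)\big).$$
A jump lowers $\Psi$ by at most $2\omega c_j$. Since $\gamma=\delta/\ell$, Lemma 10 and then (11) give
$$\Psi\ \ge\ \frac\delta2\mathbf V-2\ell^{41}\mathbf N\ \ge\ \Big(\frac\delta2-24\ell^{-17}\Big)\mathbf V-m\ \ge\ \frac\delta4\mathbf V-m.\tag{12}$$

There are at most $2^\ell$ ticks, so every class in use has $\sigma_j\le2^\ell$. By (9), $\hat s_e\le2^{\ell+1}$, and therefore $\psi(\hat s_e)\le\ell$ for every edge. Thus $\Psi\le m\ell$, and (12) gives $\mathbf V\le4(\ell+1)m/\delta$. Together with (10) and (11), this yields
$$\sum_j(N_j+\mathrm{Vol}_j)=\tilde O(m).\tag{13}$$
By Lemma 11, all batches together take $\tilde O(m)$ time. In particular, there are $\tilde O(m)$ rule applications, changes to $H$, and created nodes.

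**Bounding slack.** By (12), $\Psi\ge-m$, and each term of $\Psi$ is at most $\ell$. So every term is at least $-m(\ell+1)$. It follows that
$$\hat s_e\ge-\Lambda\ln\big(1+m(\ell+1)\big)\ge-\Lambda\ell .$$
If $e$ is waiting or lies in a class $j\le0$, then $s_e\ge\hat s_e-\omega\ell\ge-C$. If it lies in a class $j>0$, then (9) gives $s_e\ge-\Lambda\ge-C$.

**Bounding $|H|$.** All slacks lie in $[-C,2^\ell]$. By (8), only $O(\ell/\gamma)$ classes are ever used. Each has at most $\ell$ batches at a time, and each batch has at most $3n$ nodes. So $\tilde O(n)$ nodes exist at any time, and Lemma 7 gives $|H|=\tilde O(n)$.

### 6.3 Implementing ticks

Keep the tick count $t$. Store $y_v-t$ for $v\in S$, and $y_v$ for all other vertices. For each cluster, keep the lags in two search trees. Nodes whose vertex is in $S$ have key $z_a-t$ in the first tree. The other nodes have key $z_a$ in the second. Ticks change no stored value, and counting queries still take $O(\log n)$ time.

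While $S$ is fixed, $z_a-z_b$ grows only when $a$ is in the first tree and $b$ is in the second. So the maximum of the first tree and the minimum of the second determine when the spread next reaches $\omega\theta_j$. Keep these times for all clusters in one priority queue.

Advance moves $t$ directly to the earliest such time, or to the requested time if that comes first. No action would be triggered by the ticks in between. Each interruption is followed by an application of Rule 3, so there are $\tilde O(m)$ interruptions.

Each vertex keeps a list of its nodes, and Add and Reset move these nodes between trees. From one Reset to the next, each node moves at most twice. The nodes involved are the $\tilde O(n)$ that exist at the start of this period and those created during it. Only $\tilde O(m)$ nodes are created overall. So these moves cost $\tilde O(m+n)$ in total, plus $\tilde O(n)$ per Reset.

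This proves Theorem 4, and with it Theorems 1–3. ∎
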